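\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\tW}{\widetilde W}
\newcommand{\bw}{{\bf w}}
\newcommand{\bL}{{\bf \Lambda}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{$\ \ \Box$\medskip}

\begin{document}

\title{Fusion rules in the category $\cO$ for\\ modular invariant representations\\ of affine Lie algebras}
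\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L(k,0)$ be the simple affine vertex operator algebra of an arbitrary
simple Lie algebra at an admissible level. We express the fusion rules among
all its irreducible modules in the category $\cO$ through those among ordinary
modules, and we show that this category is a braided tensor category. Both
results follow from a Borel--Weil--Bott theorem for conformal blocks on the
projective line. For simply laced algebras we deduce that the Verlinde formula
for the Kac--Wakimoto $S$-matrix, including its negative values, gives the
Euler characteristic of higher conformal blocks.
\end{abstract}

\section{Introduction}

The fusion rules of a vertex operator algebra (VOA) are the dimensions of its
spaces of intertwining operators [FHL]. For the simple affine VOA $L(k,0)$ of
positive integral level they are given by the Verlinde formula. At a
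fractional admissible level there is still a finite set of highest weight
modules with modular invariant characters [KW1], [KW2]. Adamovi\'c and Milas
[AM] proved for $sl_2$ that these are the irreducible $L(k,0)$--modules in the
category $\cO$, and that this category is semisimple. Arakawa [A] proved their
conjecture for all simple Lie algebras.

The paper [AM] ends with the question of fusion rules for these modules. Koh
and Sorba [KS] had found that the Verlinde formula produces negative integers
here (see also [BF], [MW]). For $sl_2$ the fusion rules were calculated by
Dong, Li and Mason [DLM], who used $A(V)$--theory and the explicit singular
vectors of [MFF]. Creutzig and Ridout [CRi] explained the negative signs in
that case by spectral flow. In higher rank the general results known to us
concern the ordinary modules, whose top levels are finite-dimensional [CHY],
[C], [AL], [LW]. For a simply laced algebra of rank $r$ and a level with
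denominator $q$, these are one in $q^r$ of the irreducible modules.

In this paper we treat all irreducible modules in $\cO$, for every simple Lie
algebra and every admissible level. Each admissible weight has the form
$\Lambda=t_\mu\circ\lambda$, where $\lambda$ is ordinary, $\mu$ is a coweight
and $\circ$ is a natural action of the extended affine Weyl group. To each
positive root $\alpha$ we attach a rational number $0\le a_\alpha(\Lambda)<1$.
The main theorem (theorem \ref{main}) says that
$$
L(k,\Lambda_1)\times L(k,\Lambda_2)=
\sum_{\nu}N_{\lambda_1\lambda_2}^{\nu}\,L(k,t_{\mu_1+\mu_2}\circ\nu)
$$
if $a_\alpha(\Lambda_1)+a_\alpha(\Lambda_2)<1$ for all $\alpha>0$, and that
the product is zero otherwise. The ordinary fusion rules
$N_{\lambda_1\lambda_2}^{\nu}$ are an input of this formula. For simply laced
algebras they are the usual Verlinde coefficients [C]; for the other types see
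remark \ref{ordrem}.

If the inequality fails for exactly $c$ roots, the missing terms appear in
homological degree $c$, in the derived fibre of the sheaf of coinvariants.
This is a case of a Borel--Weil--Bott theorem for any number of points
(theorem \ref{bwb}). In Section 4 we use it to construct a braided tensor
structure on $\cO$. In Section 5 we show that $(-1)^c$ is the sign in the
Verlinde formula.

The proof needs no formula for singular vectors. It moves the bundle and the
highest weights together by simple reflections, in the manner of Demazure's
proof of Bott's theorem [D]. The functor attached to a reflection is well
known: it is the twisting functor of [Ark], or the Radon transform of [BB1]
and [KT]. A homological treatment of fusion at integral level is due to
Teleman [T].

Coinvariants of non-ordinary modules depend on a Borel subalgebra at each
marked point. Intertwining operators in $\cO$ correspond to two equal Borel
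subalgebras and an opposite one. Three Borel subalgebras in general position
lead to different numbers, which were studied for $sl_2$ in [AY], [FM] and for
$sl_3$ in [FGP]. We do not consider them here.

\section{Preliminaries}

\subsection{Affine Lie algebras}

Let $\g$ be a simple Lie algebra over $\C$ with Cartan subalgebra $\h$, roots
$R\supset R_+$, Weyl group $W$, longest element $w_0$ and Weyl vector $\rho$.
Let $P$ and $P^\vee$ be the weight and coweight lattices. We identify $\h$ with
$\h^*$ by the invariant form for which long roots have square length $2$. Let
$h$, $h^\vee$ and $r^\vee$ be the Coxeter, dual Coxeter and lacing numbers.
Let $G$ be the adjoint group, and $T\subset B$ its maximal torus and Borel
subgroup. Let $I\subset G[[z]]$ be the preimage of $B$.

Set $\hg=\g((z))\oplus\C K$. The real root $\alpha+m\delta$ has root space
$\g_\alpha z^m$. We write $\hat R_+$ for the positive real roots, $\alpha_i$
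for the simple roots of $\hg$, and $e_i,f_i$ for the Chevalley generators. The
extended affine Weyl group $\tW=W\ltimes P^\vee$ acts by
$$t_\mu(\alpha+m\delta)=\alpha+(m-\langle\alpha,\mu\rangle)\delta .$$
It is generated by the simple reflections $s_i$ and the elements $\pi$ of
length zero. We choose representatives $\dot w\in G((z))$, with
$\dot t_\mu=z^{-\mu}$. For a $\hg$--module $M$, let $M^w$ be the same space on
which $x$ acts as ${\rm Ad}(\dot w^{-1})x$.

Fix a level $k$ and set $\kappa=k+h^\vee$. We identify $\Lambda\in\h^*$ with
the affine weight of level $k$ and finite part $\Lambda$, taken modulo
$\delta$. The shifted action of $\tW$ is written $w\cdot\Lambda$, so that
$t_\mu\cdot\Lambda=\Lambda+\kappa\mu$. Let $V(\Lambda)$ and $L(k,\Lambda)$ be
the irreducible highest weight modules for $\g$ and $\hg$. Set
$\Lambda^*=-w_0\Lambda$.

\subsection{Coinvariants and higher conformal blocks}

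We recall the localization construction ([BB2], [FB, Chapters 17, 18]). Fix
distinct points $x_1,\dots,x_n\in\PP^1$, $n\ge1$, with local coordinates
$z_a$. Let $\hat\cB$ be the moduli scheme of $G$--bundles ${\cal E}$ on
$\PP^1$ with trivializations on the formal discs at the $x_a$ and with a basis
vector of $\det R\Gamma({\rm ad}\,{\cal E})$. A central extension $\hat G$ of
$\prod_aG((z_a))$ by $\C^*$ acts on $\hat\cB$ from the right by regluing. Its
Lie algebra is $\bigoplus_a\g((z_a))\oplus\C K$. Let $\hat I\subset\hat G$ be
the preimage of $I^n$. Then $\cB=\hat\cB/\hat I$ is the smooth stack of
$G$--bundles with $B$--reductions at the $x_a$.

Let $\bL=(\Lambda_1,\dots,\Lambda_n)$ and $M=\bigotimes_aL(k,\Lambda_a)$. Let
$\chi$ be the character by which ${\rm Lie}\,\hat I$ acts on the highest weight
vector. Consider a smooth affine variety $S$ and a morphism
$\varphi:S\to\hat\cB$. The sections of ${\rm ad}\,{\cal E}$ away from the
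marked points form a Lie algebra $\g_\varphi$. It is the stabilizer of
$\varphi$ in $\C[S]\hat\otimes{\rm Lie}\,\hat G$. Set
$$\cC_\varphi(\bL)=(\C[S]\otimes M)/\g_\varphi(\C[S]\otimes M).$$
The derivative of $\varphi$ along a vector field $\xi$ is given by an element
$\tilde\xi\in\C[S]\hat\otimes{\rm Lie}\,\hat G$, unique modulo $\g_\varphi$.
The operators $\xi+\tilde\xi$ make $\cC_\varphi(\bL)$ a $D_S$--module.

For a morphism $\gamma:S\to\hat G$ we have
$\g_{\varphi\gamma}={\rm Ad}(\gamma^{-1})\g_\varphi$, and $\tilde\xi$ is
replaced by ${\rm Ad}(\gamma^{-1})\tilde\xi+\gamma^{-1}\xi(\gamma)$. The
action of ${\rm Lie}\,\hat I$ on $M$, shifted by $-\chi$, integrates to
$\hat I$. Hence
\begin{equation}\label{gauge}
\cC_{\varphi\gamma}(\bL)\cong\cC_\varphi(\bL)\otimes
\bigl(\C[S],\,d+\chi(\gamma^{-1}d\gamma)\bigr)
\qquad\mbox{for }\gamma:S\to\hat I .
\end{equation}
In this way the modules $\cC_\varphi(\bL)$ are the inverse images of a
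coherent twisted $D$--module $\cC(\bL)$ on $\cB$.

Its derived inverse images $L_j\cC_\varphi(\bL)$, $j\ge0$, are also
$D_S$--modules which satisfy (\ref{gauge}). We call $\varphi$ a {\em chart} if
$S\to\cB$ is smooth. There is a chart through every point of $\hat\cB$. For a
chart $\varphi$ and a smooth closed subvariety $S'\subset S$ we have
$$L_j\cC_{\varphi|S'}(\bL)={\rm Tor}_j^{\C[S]}(\C[S'],\cC_\varphi(\bL)).$$

\begin{definition}
For a point $\varphi\in\hat\cB$, the spaces
$H_j(\varphi;\bL)=L_j\cC_\varphi(\bL)$ are called higher conformal blocks. We
set $H_j=0$ if $j$ is not a nonnegative integer.
\end{definition}

Up to isomorphism these spaces depend only on the image of $\varphi$ in $\cB$.
Let $\varphi_0$ be the trivial bundle with its obvious trivializations. For
$\bw=(w_1,\dots,w_n)\in\tW^n$ set
$$H_j(\bw;\bL)=H_j(\varphi_0\dot\bw;\bL).$$
Thus $H_0(\bw;\bL)$ is the space of coinvariants of
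$\bigotimes_aL(k,\Lambda_a)^{w_a}$ under the $\g$--valued rational functions
with poles at the $x_a$.

\subsection{Intertwining operators}

We use the definition of intertwining operators in [FHL], and denote by
$N_{\Lambda_1\Lambda_2}^{\Lambda_3}$ the dimension of the space of
intertwining operators
$L(k,\Lambda_1)\otimes L(k,\Lambda_2)\to L(k,\Lambda_3)\{x\}$.

Let $L(k,\Lambda)'$ be the contragredient module, formed from the duals of the
joint eigenspaces of $\h$ and $L_0$. It is irreducible, and its top level has
lowest weight $-\Lambda$. So $L(k,\Lambda)'\cong L(k,\Lambda^*)^{w_0}$. We set
$$
H_j(\Lambda_1,\dots,\Lambda_m\,|\,\Lambda)=
H_j(1,\dots,1,w_0\,;\,\Lambda_1,\dots,\Lambda_m,\Lambda^*).
$$
An intertwining operator ${\cal Y}$ gives the invariant form
$\langle u_3',{\cal Y}(u_1,1)u_2\rangle$ for the points $1,0,\infty$.
Conversely, invariance of a trilinear form is the Jacobi identity for the
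generating fields, and the dependence on $x$ is recovered by conjugation with
$x^{L_0}$. The coefficients so obtained lie in $L(k,\Lambda_3)$, because the
form is $\h$--invariant and the joint eigenspaces are finite-dimensional. This
is the usual identification
\begin{equation}\label{int}
N_{\Lambda_1\Lambda_2}^{\Lambda_3}=\dim H_0(\Lambda_1,\Lambda_2\,|\,\Lambda_3)^* .
\end{equation}

\section{Fusion rules for VOA $L(k,0)$ in the category $\cO$}

\subsection{Modular invariant representations}

From now on $k$ is admissible. This means that $\kappa=p/q$ with coprime
positive integers $p,q$, where $p\ge h^\vee$ if $(q,r^\vee)=1$, and $p\ge h$
otherwise.

Let $R(\Lambda)$ be the set of real roots $\beta$ with
$\langle\Lambda+\hat\rho,\beta^\vee\rangle\in\Z$, where $\hat\rho$ is the
affine Weyl vector. Let $R(\Lambda)_+=R(\Lambda)\cap\hat R_+$, and let
$W(\Lambda)$ be the group generated by the reflections in these roots. We have
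$$R(0)=\{\alpha+mq_\alpha\delta\ :\ \alpha\in R,\ m\in\Z\},$$
where $q_\alpha=q/r^\vee$ if $r^\vee$ divides $q$ and $\alpha$ is short, and
$q_\alpha=q$ otherwise. Also $W(0)=W\ltimes Q_k$ for a sublattice $Q_k$ of
finite index in $P^\vee$.

\begin{definition}
$P^k$ is the set of $\Lambda\in\h^*$ such that $R(\Lambda)$ is
$\tW$--conjugate to $R(0)$ and $\langle\Lambda+\hat\rho,\beta^\vee\rangle>0$
for all $\beta\in R(\Lambda)_+$. The weights in $P^k\cap P$ are called
ordinary.
\end{definition}

A weight $\lambda\in P^k$ is ordinary if and only if $R(\lambda)=R(0)$. It is
then dominant integral. We use the following results.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] ([A]) The irreducible $L(k,0)$--modules in the category $\cO$ are
the $L(k,\Lambda)$, $\Lambda\in P^k$. Every $L(k,0)$--module in $\cO$ is
completely reducible.
\item[(b)] ([KW1]) For $\Lambda\in P^k$ we have
${\rm ch}\,L(k,\Lambda)=D^{-1}\sum_{w\in W(\Lambda)}\varepsilon(w)e^{w\cdot\Lambda}$,
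where $D=\prod_{\beta>0}(1-e^{-\beta})^{{\rm mult}\,\beta}$.
\item[(c)] ([AL]) For ordinary weights the number
$N(\lambda_1,\dots,\lambda_n)=\dim H_0(1,\dots,1;\lambda_1,\dots,\lambda_n)$
is finite and independent of the points, and
$$N(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=
\sum_{\nu\ {\rm ordinary}}N(\lambda_1,\lambda_2,\nu^*)\,N(\nu,\lambda_3,\lambda_4).$$
\item[(d)] ([C]) If $\g$ is simply laced, the ordinary fusion rules
$N_{\lambda_1\lambda_2}^\nu=N(\lambda_1,\lambda_2,\nu^*)$ are those of the
integrable modules of level $p-h^\vee$.
\end{itemize}
\end{theorem}

Let $w\in\tW$ and $\Lambda\in P^k$. The set $wW(\Lambda)\cdot\Lambda$ is a
regular orbit of $W(w\cdot\Lambda)$. Since $\kappa>0$, it contains a unique
element of $P^k$, which we denote by $w\circ\Lambda$. Explicitly,
$w\circ\Lambda=y\cdot\Lambda$, where $y$ is the element of $wW(\Lambda)$ with
$yR(\Lambda)_+\subset\hat R_+$. This defines an action of $\tW$ on $P^k$. It
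satisfies $R(w\circ\Lambda)=wR(\Lambda)$ and
$$
\pi\circ\Lambda=\pi\cdot\Lambda,\qquad
s_i\circ\Lambda=\begin{cases}s_i\cdot\Lambda&\mbox{if }\alpha_i\notin R(\Lambda),\\
\Lambda&\mbox{if }\alpha_i\in R(\Lambda).\end{cases}
$$
Ordinary weights are fixed by $W(0)$. Every $\Lambda\in P^k$ has
$R(\Lambda)=t_\mu R(0)$ for some $\mu\in P^\vee$. For any such $\mu$ we have
$\Lambda=t_\mu\circ\lambda$ with $\lambda$ ordinary.

\begin{definition}
For $\Lambda\in P^k$ and $\alpha\in R_+$ set
$$a_\alpha(\Lambda)=q_\alpha^{-1}\min\{m\ge0\ :\ \alpha+m\delta\in R(\Lambda)\},
\qquad a(\Lambda)=\sum_{\alpha\in R_+}a_\alpha(\Lambda).$$
\end{definition}

Thus $a_\alpha(t_\mu\circ\lambda)$ is the fractional part of
$-\langle\alpha,\mu\rangle/q_\alpha$. More generally, for $w\in\tW$ set
\begin{gather*}
n_\alpha(w)=\min\{m:\alpha+m\delta\in w\hat R_+\},\qquad
m_\alpha(w,\Lambda)=\min\{m:\alpha+m\delta\in wR(\Lambda)_+\},\\
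a(w,\Lambda)=\sum_{\alpha\in R_+}
\Bigl(\frac{m_\alpha(w,\Lambda)}{q_\alpha}-n_\alpha(w)\Bigr).
\end{gather*}
For $\alpha\in R_+$ and ordinary $\lambda$ we have
\begin{gather*}
n_\alpha(t_\mu)=m_\alpha(t_\mu,\lambda)=-\langle\alpha,\mu\rangle,\\
n_\alpha(w_0)=1,\qquad m_\alpha(w_0,\Lambda^*)=q_\alpha(1-a_\alpha(\Lambda)).
\end{gather*}
Therefore
\begin{equation}\label{ages}
a(1,\Lambda)=a(\Lambda),\quad a(w_0,\Lambda^*)=-a(\Lambda),\quad
a(t_\mu,\lambda)=\sum_{\alpha\in R_+}(1-q_\alpha^{-1})\langle\alpha,\mu\rangle .
\end{equation}

\begin{lemma}\label{comb}
Suppose that $w\alpha_i=\alpha+m\delta$ with $\alpha\in R_+$. Then
$n_\alpha(w)=m$, $n_\alpha(ws_i)=m+1$, and $n_\beta(ws_i)=n_\beta(w)$ for all
other $\beta\in R_+$. Moreover
$$a(w,s_i\circ\Lambda)-a(ws_i,\Lambda)=
\begin{cases}1&\mbox{if }\alpha_i\notin R(\Lambda),\\
0&\mbox{if }\alpha_i\in R(\Lambda).\end{cases}$$
\end{lemma}
\pf The set $ws_i\hat R_+$ is obtained from $w\hat R_+$ by changing the sign
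of $\alpha+m\delta$. This gives the first statement. If
$\alpha_i\notin R(\Lambda)$, then $ws_iR(\Lambda)_+=wR(s_i\circ\Lambda)_+$, so
the numbers $m_\beta$ agree on both sides. If $\alpha_i\in R(\Lambda)$, then
$ws_iR(\Lambda)_+$ is obtained from $wR(\Lambda)_+$ by the same change of sign.
So $m_\alpha$ increases by $q_\alpha$, and the other $m_\beta$ do not change.
\epf

\subsection{Twisting by a simple reflection}

The triple $e_i,\alpha_i^\vee,f_i$ at a marked point integrates to a
homomorphism $SL_2\to\hat G$. We take
$\dot s_i=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and set
$$\gamma_i(v)=\exp(ve_i)\,\dot s_i,\qquad v\in\A^1 .$$
Then $\gamma_i^{-1}\partial_v\gamma_i=-f_i$, and for $v\ne0$
\begin{equation}\label{sl2}
\gamma_i(v)=\exp(v^{-1}f_i)
\begin{pmatrix}v&-1\\0&v^{-1}\end{pmatrix}.
\end{equation}

\begin{lemma}\label{twist}
Let $\Lambda\in P^k$, $\alpha_i\notin R(\Lambda)$ and $L=L(k,\Lambda)$. Let
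$x\in\hg$ act on $L[v]$ as ${\rm Ad}(\gamma_i(v)^{-1})x$. This action commutes
with $\partial=\partial_v-f_i$, and
$L[v]/\partial L[v]\cong L(k,s_i\cdot\Lambda)$.
\end{lemma}
\pf The first statement follows from
$\partial=\partial_v+\gamma_i^{-1}\partial_v\gamma_i$. For the second we adjoin
the degree derivation to $\hg$ and compare characters.

The operator $f_i$ is not locally nilpotent on the irreducible module $L$, so
it is injective. Filtering by the degree in $v$, we see that the cokernel of
$\partial$ has the basis $v^lu$, where $l\ge0$ and $u$ runs over a weight basis
of a complement to $f_iL$. An element $x$ of the affine Cartan subalgebra acts
as $x'+\alpha_i(x')vf_i$, where $x'=s_ix$. Since
$v^{l+1}f_iu\equiv(l+1)v^lu$, the class of $v^lu$ has weight
$s_i({\rm wt}\,u)-(l+1)\alpha_i$.

The product $D/(1-e^{-\alpha_i})$ is $s_i$--invariant. By theorem
\ref{known}(b), the character of the cokernel is therefore
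$$
s_i\bigl({\rm ch}(L/f_iL)\bigr)\sum_{l\ge1}e^{-l\alpha_i}
=D^{-1}\sum_{w\in W(\Lambda)}\varepsilon(w)e^{s_iw\cdot\Lambda}
={\rm ch}\,L(k,s_i\cdot\Lambda).
$$
A weight module with this character is isomorphic to $L(k,s_i\cdot\Lambda)$.
\epf

In the rest of the paper all $\Lambda_a$ lie in $P^k$. We fix one marked point
$x_a$ and let $\dot s_i$, $\dot\pi$, $\gamma_i(v)$ act at this point. We write
$s_i\circ\bL$ and $\bw s_i$ for the tuples in which only the $a$-th entry is
changed, and similarly for $\pi$.

\begin{proposition}\label{radon}
Let $\varphi\in\hat\cB$.
\begin{itemize}
\item[(1)] $H_j(\varphi;\pi\circ\bL)\cong H_j(\varphi\dot\pi;\bL)$.
\item[(2)] If $\alpha_i\in R(\Lambda_a)$, then
$H_j(\varphi;\bL)\cong H_j(\varphi\dot s_i;\bL)$.
\item[(3)] Let $\alpha_i\notin R(\Lambda_a)$. Let
$E_j=L_j\cC_{\varphi\gamma_i}(\bL)$, a module over the Weyl algebra
$\C\langle v,\partial\rangle$. There are exact sequences
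\begin{gather}
0\to E_j/\partial E_j\to H_j(\varphi;s_i\circ\bL)\to\ker(\partial|E_{j-1})\to0,
\label{ex1}\\
0\to E_j/vE_j\to H_j(\varphi\dot s_i;\bL)\to\ker(v|E_{j-1})\to0 .\label{ex2}
\end{gather}
\end{itemize}
\end{proposition}
\pf (1) The element $\dot\pi$ normalizes $\hat I$, so it takes charts to
charts. Also $L(k,\Lambda)^\pi\cong L(k,\pi\cdot\Lambda)$.

(2) Let $\psi':S'\to\hat\cB$ be a chart through $\varphi$. The stack $\cB$ is a
$\PP^1$--bundle over $\cB_i=\hat\cB/\hat I_i$, where $\hat I_i$ is generated by
$\hat I$ and our $SL_2$. Hence
$$S'\times\PP^1=S'\times_{\cB_i}\cB\longrightarrow\cB$$
is smooth. So $(s,g)\mapsto\psi'(s)g$ is a chart when $g$ runs over $SL_2$, and
also when $g$ runs over one of the lines $\exp(yf_i)$, $\gamma_i(v)$.

If $\alpha_i\in R(\Lambda_a)$, the group $SL_2$ acts on $L(k,\Lambda_a)$. This
action identifies the module of coinvariants on $S'\times SL_2$ with the
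inverse image of $\cC_{\psi'}(\bL)$, and (2) follows.

(3) We use the chart $\psi(s,y)=\psi'(s)\exp(yf_i)$ on $S=S'\times\A^1$. Let
$E=\cC_{\psi\gamma_i}(\bL)$ be the module of coinvariants for the chart
$\psi\gamma_i$ on $S\times\A^1$. The vector field $\partial_v$ acts on $E$ by
the $\C[S]$--linear operator $\partial=\partial_v-f_i$. We claim that there is
an exact sequence of $D_S$--modules
\begin{equation}\label{ex0}
0\to E\stackrel{\partial}{\longrightarrow}E\to\cC_\psi(s_i\circ\bL)\to0 .
\end{equation}
Coinvariants are right exact, so lemma \ref{twist} identifies the cokernel.

To prove injectivity, invert $v$ and use the coordinates $s$, $y'=y+v^{-1}$,
$v$. By (\ref{sl2}) and (\ref{gauge}),
$$E[v^{-1}]\cong\bigoplus_{l\in\Z}\cC_\psi(\bL)\,v^{l+b},\qquad
b=\langle\Lambda_a,\alpha_i^\vee\rangle\notin\Z,$$
and $\partial$ becomes $\partial_v-v^{-2}\partial_{y'}$. If $uv^{l+b}$ is the
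highest term of an element, then its image has the nonzero highest term
$(l+b)uv^{l+b-1}$. Thus every element of $\ker(\partial|E)$ is killed by a
power of $v$. Since $[\partial,v]=1$, such an element is zero. This proves
(\ref{ex0}).

Now apply ${\rm Tor}^{\C[S]}(\C,-)$ at the point of $S$ which maps to
$\varphi$. We have ${\rm Tor}_j^{\C[S]}(\C,E)=E_j$, so the long exact sequence
gives (\ref{ex1}). Sequence (\ref{ex2}) is obtained by restricting $E$ first to
the line and then to its point $v=0$.
\epf

\subsection{Fundamental lemma}

\begin{definition}
A tuple $\bw\in\tW^n$ is called positive if $\sum_an_\alpha(w_a)\le1$ for all
$\alpha\in R_+$.
\end{definition}

The tuples $(1,\dots,1)$ and $(1,\dots,1,w_0)$ are positive. So is
$(t_{\mu_1},\dots,t_{\mu_n})$ when all $\mu_a$ are dominant.

\begin{lemma}\label{fund}
Suppose that $w_a\alpha_i=\alpha+m\delta$ with $\alpha\in R_+$, that $\bw s_i$
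is positive, and that $\alpha_i\notin R(\Lambda_a)$. Then
$$H_j(\bw;s_i\circ\bL)\cong H_{j-1}(\bw s_i;\bL)\qquad\mbox{for all }j.$$
\end{lemma}
\pf By lemma \ref{comb}, the divisor $-\sum_bn_\alpha(w_b)x_b$ on $\PP^1$ has
nonnegative degree. Hence there is a rational function $f$, regular away from
the marked points, such that
$${\rm ord}_{x_b}f\ge n_\alpha(w_b)\ \mbox{ for all }b,\qquad{\rm ord}_{x_a}f=m .$$
Let $e_\alpha\in\g_\alpha$ be nonzero and set $g(v)=\exp(vfe_\alpha)$. This is
an automorphism of the trivial bundle away from the marked points, so it fixes
$\varphi_0$ up to the central $\C^*$.

At each point $x_b$ we have $\dot w_b^{-1}g(v)\dot w_b\in I$. At $x_a$ we have,
after rescaling $f$,
$${\rm Ad}(\dot w_a^{-1})(fe_\alpha)=e_i+\eta,\qquad
\eta\in\prod_{l\ge1}\hg_{\alpha_i+l\delta}.$$
The element $\eta$ commutes with $e_i$, and
${\rm Ad}(\dot s_i^{-1})\eta\in{\rm Lie}\,I$. Therefore
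$g(v)\dot w_a\dot s_i\in\dot w_a\gamma_i(v)I$. Setting
$\varphi=\varphi_0\dot\bw$, we obtain
$$\varphi\,\gamma_i(v)=\varphi\,\dot s_i\,\iota(v)$$
for a morphism $\iota:\A^1\to\hat I$.

Every morphism from $\A^1$ to a torus is constant, so
$\chi(\iota^{-1}d\iota)=0$. By (\ref{gauge}), $E_j$ is the derived inverse image
of $\cC(\bL)$ under a constant map. That is,
$$E_j\cong\C[v]\otimes H_j(\bw s_i;\bL),\qquad\partial=\partial_v\otimes1 .$$
So $\partial$ is surjective with kernel $H_j(\bw s_i;\bL)$, and the lemma
follows from (\ref{ex1}).
\epf

\subsection{Calculation of higher conformal blocks}

Set $d(\bw,\bL)=\sum_aa(w_a,\Lambda_a)$.

\begin{proposition}\label{move}
Let $\bw$ and $\bw'$ be positive, and suppose that
$w_a\circ\Lambda_a=w'_a\circ\Lambda'_a$ for all $a$. Set $d=d(\bw,\bL)$ and
$d'=d(\bw',\bL')$. Then
$$H_{d+j}(\bw;\bL)\cong H_{d'+j}(\bw';\bL')\qquad\mbox{for all }j\in\Q .$$
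\end{proposition}
\pf Write $w\ge w'$ if $n_\alpha(w)\le n_\alpha(w')$ for all $\alpha\in R_+$.
A tuple stays positive when an entry is increased. For sufficiently dominant
$\mu$, the element $t_\mu$ is greater than all $w_a$ and $w_a'$. Comparing both
tuples with $(t_\mu,\dots,t_\mu)$ one entry at a time, we may assume that
$\bw$ and $\bw'$ differ only at $a$, and that $w_a\ge w'_a$.

Choose a reduced expression $w_a^{-1}w'_a=s_{i_1}\cdots s_{i_l}\pi$. The roots
$$\beta_u=w_as_{i_1}\cdots s_{i_{u-1}}\alpha_{i_u},\qquad1\le u\le l,$$
lie in $w_a\hat R_+$ and not in $w'_a\hat R_+$. If $\beta_u$ had a negative
finite part, then $-\beta_u$ would contradict $w_a\ge w'_a$. So lemma
\ref{comb} applies at each step of the chain
$w_a,\ w_as_{i_1},\ w_as_{i_1}s_{i_2},\dots$ The chain is decreasing, and all
the corresponding tuples are positive.

At each step we change the weight so that $w_a\circ\Lambda_a$ stays fixed. If
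the simple root is not integral, the homological degree changes by one
according to lemma \ref{fund}. If it is integral, the degree does not change,
by proposition \ref{radon}(2). By lemma \ref{comb}, $d$ changes in the same way
in both cases. For the last step we use proposition \ref{radon}(1) and the
equality $a(w\pi,\Lambda)=a(w,\pi\circ\Lambda)$.
\epf

\begin{lemma}\label{base}
Let $\Lambda_2,\dots,\Lambda_n$ be ordinary. Then $H_j(1,\dots,1;\bL)=0$ for
$j>0$. If $\Lambda_1$ is not ordinary, this holds also for $j=0$.
\end{lemma}
\pf The trivial bundle on $\PP^1$ has no deformations, so
$G\backslash(G/B)^n$ is an open substack of $\cB$. Let $\tilde G$ be the simply
connected cover of $G$. Then
$(g_2,\dots,g_n)\mapsto\varphi_0(1,g_2,\dots,g_n)$ is a chart on
$S=\tilde G^{n-1}$. The group $\tilde G$ acts on ordinary modules, so the module
of coinvariants for this chart is isomorphic to
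$\C[S]\otimes H_0(1,\dots,1;\bL)$. It is free, which proves the first statement.

If $\Lambda_1\notin P$, then $0$ is not a weight of the diagonal $\h$ on the
tensor product. Hence the coinvariants vanish.
\epf

We put $N(\Lambda,\lambda_2,\dots,\lambda_n)=0$ when $\Lambda$ is not ordinary.

\begin{theorem}\label{bwb}
Let $\bw\in\tW^n$ be positive and $\Lambda_1,\dots,\Lambda_n\in P^k$. Write
$w_a\circ\Lambda_a=t_{\mu_a}\circ\lambda_a$ with $\lambda_a$ ordinary. Set
$\mu=\sum_a\mu_a$ and $d=d(\bw,\bL)$. Then $H_j(\bw;\bL)=0$ for $j\ne d$, and
$$\dim H_d(\bw;\bL)=N(t_\mu\circ\lambda_1,\lambda_2,\dots,\lambda_n).$$
\end{theorem}
\pf Adding elements of $Q_k$ to the $\mu_a$ changes neither
$t_{\mu_a}\circ\lambda_a$ nor $t_\mu\circ\lambda_1$. So we may assume that all
$\mu_a$ are dominant. By proposition \ref{move} we may replace $(\bw;\bL)$ by
$$(t_{\mu_1},\dots,t_{\mu_n};\lambda_1,\dots,\lambda_n).$$
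The tuples $(t_{\mu_1},\dots,t_{\mu_n})$ and $(t_\mu,1,\dots,1)$ give the same
point of $\cB$, because a $T$--bundle on $\PP^1$ is determined by its degree.
By (\ref{ages}) they also give the same value of $d$.

Applying proposition \ref{move} once more, we arrive at
$$(1,\dots,1;\,t_\mu\circ\lambda_1,\lambda_2,\dots,\lambda_n).$$
Here $d=0$ if $t_\mu\circ\lambda_1$ is ordinary, and the theorem follows from
lemma \ref{base}.
\epf

\begin{corollary}\label{inout}
Let $\Lambda_a=t_{\mu_a}\circ\lambda_a$, $1\le a\le m$, with $\lambda_a$
ordinary. Set $\mu=\sum_a\mu_a$ and
$$c=\sum_{\alpha\in R_+}
\lfloor a_\alpha(\Lambda_1)+\dots+a_\alpha(\Lambda_m)\rfloor .$$
Let $\Lambda\in P^k$. Then $H_j(\Lambda_1,\dots,\Lambda_m\,|\,\Lambda)=0$ unless
$j=c$ and $\Lambda=t_\mu\circ\nu$ with $\nu$ ordinary. In that case its
dimension is $N(\lambda_1,\dots,\lambda_m,\nu^*)$.
\end{corollary}
\pf Write $\Lambda=t_{\mu'}\circ\nu$ with $\nu$ ordinary. Then
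$w_0\circ\Lambda^*=t_{-\mu'}\circ\nu^*$. By theorem \ref{bwb}, all $H_j$ vanish
unless $t_{\mu-\mu'}R(0)=R(0)$. In that case $R(\Lambda)=t_\mu R(0)$, and we may
choose $\mu'=\mu$. Then $a_\alpha(\Lambda)$ is the fractional part of
$\sum_aa_\alpha(\Lambda_a)$. By (\ref{ages}) we get
$d=\sum_aa(\Lambda_a)-a(\Lambda)=c$.
\epf

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\g$ be any simple Lie algebra and $k$ an admissible level. Let
$\Lambda_1=t_{\mu_1}\circ\lambda_1$ and $\Lambda_2=t_{\mu_2}\circ\lambda_2$,
with $\lambda_1,\lambda_2$ ordinary. If
$$a_\alpha(\Lambda_1)+a_\alpha(\Lambda_2)<1\qquad\mbox{for all }\alpha\in R_+,$$
then
\begin{equation}\label{rule}
\sum_{\Lambda\in P^k}N_{\Lambda_1\Lambda_2}^{\Lambda}\,[\Lambda]=
\sum_{\nu\ {\rm ordinary}}N_{\lambda_1\lambda_2}^{\nu}\,[t_{\mu_1+\mu_2}\circ\nu].
\end{equation}
Otherwise $N_{\Lambda_1\Lambda_2}^{\Lambda}=0$ for all $\Lambda\in P^k$.

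In both cases, let $c$ be the number of roots for which the inequality fails.
Then $H_j(\Lambda_1,\Lambda_2\,|\,\Lambda)=0$ for $j\ne c$, and
$\dim H_c(\Lambda_1,\Lambda_2\,|\,\Lambda)$ is the coefficient of $[\Lambda]$
on the right side of (\ref{rule}).
\end{theorem}
\pf Apply corollary \ref{inout} with $m=2$, and use (\ref{int}).
\epf

\begin{remark}\label{ordrem}
For simply laced $\g$, theorems \ref{main} and \ref{known}(d) give all fusion
rules in closed form. For the other types, Liu and Wang [LW] identify the
ordinary fusion rules with those of quantum group tilting modules, assuming a
Kazhdan--Lusztig equivalence whose proof they announce. Theorem \ref{main}
depends on neither of these results.
\end{remark}

\begin{remark}
Let $\g=sl_2$, with fundamental weight $\omega$. Then $P^k$ consists of the
weights $(n-m\kappa)\omega=t_{-m\omega}\circ n\omega$, where $0\le n\le p-2$ and
$0\le m\le q-1$, and $a_\alpha=m/q$. In a product the numbers $n$ are fused at
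level $p-2$ and the numbers $m$ are added. The product is zero if
$m_1+m_2\ge q$. This is the result of [DLM].
\end{remark}

\begin{remark}
Let $p=h^\vee$ and $(q,r^\vee)=1$. Then $0$ is the only ordinary weight, and
$t_\mu\circ0\mapsto\exp(-2\pi i\mu/q)$ identifies $P^k$ with the group $T[q]$
of $q$--torsion points of $T$. The number $a(\Lambda)$ is the age of this
element acting on ${\mathfrak n}_+$. So the fusion ring is the Chen--Ruan
cohomology ring [CR] of the orbifold $[{\mathfrak n}_+/T[q]]$.
\end{remark}

\section{Tensor structure on the category $\cO$}

Let $\cO_k$ be the category of finite direct sums of the modules
$L(k,\Lambda)$, $\Lambda\in P^k$. The fusion rules are finite. Hence for
$M_1,M_2\in\cO_k$ there is a module $M_1\boxtimes M_2\in\cO_k$ with an
intertwining operator
$M_1\otimes M_2\to(M_1\boxtimes M_2)\{x\}$ which is universal among those with
target in $\cO_k$. By universality, its coefficients span $M_1\boxtimes M_2$.

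For ordinary modules this product is associative by [CHY]. When $q>1$ the
category $\cO_k$ is not closed under contragredients, so the general theorem
of [HLZ] does not apply to it. We obtain associativity from corollary
\ref{inout}.

\begin{theorem}\label{tensor}
The category $\cO_k$ with the product $\boxtimes$ is a braided tensor category
with unit $L(k,0)$. Its associativity isomorphisms identify products of
intertwining operators with iterates.
\end{theorem}
\pf Let $M_a=L(k,\Lambda_a)$, $1\le a\le m$, and $M=L(k,\Lambda)$. Choose a
bracketing of $M_1\boxtimes\dots\boxtimes M_m$ and a morphism $F$ from this
module to $M$. Compose $F$ with the universal intertwining operators and pair
with $M'$. We obtain a formal series $\Phi_F$, in which $M_a$ is placed at
$z_a$ and $z_m=0$.

{\em Step 1. The series $\Phi_F$ converges.}
On the top levels, $\Phi_F$ is a formal solution of the
Knizhnik--Zamolodchikov equations with values in
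$${\rm Hom}_\g(V(\Lambda_1)\otimes\dots\otimes V(\Lambda_m),V(\Lambda)).$$
This space is finite-dimensional. Indeed, the tensor product has
finite-dimensional weight spaces, and a homomorphism to $V(\Lambda)$ is
determined by its restriction to the weight $\Lambda$. The equations have
regular singularities. So the series converges absolutely in the usual domain
of the bracketing, and continues analytically along all paths with distinct
$z_a$.

By the Jacobi identity, every other matrix coefficient is a finite linear
combination of these, with coefficients in $\C[(z_a-z_b)^{\pm1}]$. The same
identity shows that the value $\Phi_F(z)$ at a point of the domain is a linear
form on $H_0(\Lambda_1,\dots,\Lambda_m\,|\,\Lambda)$.

{\em Step 2. For fixed $z$ the map $F\mapsto\Phi_F(z)$ is injective.}
If $\Phi_F(z)=0$, then all derivatives of $\Phi_F$ vanish at $z$ by the
$L_{-1}$--derivative property. So the series is zero. The coefficients of the
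universal operators span their targets, and therefore $F=0$.

{\em Step 3. For $m=3$ this map is bijective.}
We use the notation of corollary \ref{inout}. By theorem \ref{main}, the numbers
$a_\alpha$ are additive on nonzero products. Hence both triple products vanish
if $c>0$. If $c=0$, theorems \ref{main} and \ref{known}(c) show that both are
isomorphic to
$$\bigoplus_\nu N(\lambda_1,\lambda_2,\lambda_3,\nu^*)\,L(k,t_\mu\circ\nu).$$
In either case corollary \ref{inout} shows that the source and the target of
our map have the same dimension.

The two bracketings have the common domain $z_1>z_2>z_1-z_2>0$, in which we
take positive real powers. Thus every product of two intertwining operators
equals a unique iterate at a given point of this domain. By the
$L_{-1}$--derivative property they agree on the whole domain. This gives a
natural isomorphism
$M_1\boxtimes(M_2\boxtimes M_3)\cong(M_1\boxtimes M_2)\boxtimes M_3$.

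{\em Step 4. Coherence.}
The argument is now that of [HLZ, Section 12]. For $m=4$ the domains of all
five bracketings contain the point $z=(7,6,4,0)$. By absolute convergence we
may perform the summations there one at a time. So none of the five arrows of
the pentagon changes $\Phi_F(z)$, and the pentagon commutes by Step 2.

The braiding is induced by the skew-symmetry which replaces
${\cal Y}(u_1,x)u_2$ with $e^{xL_{-1}}{\cal Y}(u_2,e^{\pi i}x)u_1$. On the
functions $\Phi_F$ it acts by analytic continuation along a half-turn. The two
sides of each hexagon are continuations along homotopic paths of configurations
of three points, so they agree by Step 2. The unit isomorphisms are given by the
vertex operators of the modules. The triangle identity follows from the Jacobi
identity for intertwining operators.
\epf

\begin{remark}
If $\Lambda$ is not ordinary, then $a_\alpha(\Lambda)\ge1/q$ for some
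$\alpha$, and so $L(k,\Lambda)^{\boxtimes q}=0$. A nonzero rigid object of a
braided category is not nilpotent. Hence only ordinary modules can be rigid in
$\cO_k$. Note that $\boxtimes$ is taken inside $\cO_k$; it need not agree with
a tensor product taken in a larger category of weight modules.
\end{remark}

\section{Connection with the Verlinde formula}

Let $(q,r^\vee)=1$. Write $\Lambda=y\cdot\lambda$, where $\lambda$ is ordinary,
$y=t_\mu\bar y$, $\bar y\in W$ and $yR(0)_+\subset\hat R_+$. Write $\Lambda'$
in the same way. By [KW2], the modular transformation $\tau\mapsto-1/\tau$ acts
on the normalized characters by the invertible matrix
$$
S_{\Lambda\Lambda'}=C\,\varepsilon(\bar y\bar y')\,
e^{-2\pi i\left((\lambda+\rho|\mu')+(\lambda'+\rho|\mu)+\kappa(\mu|\mu')\right)}
\sum_{w\in W}\varepsilon(w)\,e^{-\frac{2\pi i}{\kappa}(w(\lambda+\rho)|\lambda'+\rho)},
$$
where $C$ is a nonzero constant. The Verlinde sums for this matrix were
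examined in [KS] and [MW]. The next theorem says which spaces they count.

\begin{theorem}\label{verl}
Let $\g$ be simply laced and $k$ admissible. For all
$\Lambda_1,\Lambda_2,\Lambda_3\in P^k$ we have
\begin{equation}\label{V}
\sum_{\Lambda'\in P^k}
\frac{S_{\Lambda_1\Lambda'}S_{\Lambda_2\Lambda'}(S^{-1})_{\Lambda'\Lambda_3}}
{S_{0\Lambda'}}
=\sum_j(-1)^j\dim H_j(\Lambda_1,\Lambda_2\,|\,\Lambda_3).
\end{equation}
Only the term $j=c$ of theorem \ref{main} can be nonzero. The fusion rule
$N_{\Lambda_1\Lambda_2}^{\Lambda_3}$ equals (\ref{V}) if $c=0$, and is zero if
$c>0$. The same holds for any $\g$ with $(q,r^\vee)=1$, provided that the
ordinary fusion rules are those of level $p-h^\vee$.
\end{theorem}
\pf Fix $\Lambda'$ and set $x=-(\lambda'+\rho)/\kappa-\mu'$. Then
$x\in\frac1pP$. For $\alpha\in R_+$, the integer
$r^\vee(\lambda'+\rho|\alpha)$ lies strictly between $0$ and $r^\vee p$, and $q$
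is prime to $r^\vee p$. So $(x|\alpha)\notin\Z$. It follows that
$S_{0\Lambda'}\ne0$, and that
$$\lambda\mapsto X(\lambda)={\rm tr}_{V(\lambda)}e^{2\pi ix}$$
is a character of the fusion ring of level $p-h^\vee$. By the Weyl character
formula,
$$s(\Lambda):=S_{\Lambda\Lambda'}/S_{0\Lambda'}=
\varepsilon(\bar y)\,e^{-2\pi i(\lambda'+\rho+\kappa\mu'|\mu)}X(\lambda).$$

We have $R(\Lambda)_+=yR(0)_+$. So
$a_\alpha(\Lambda)+\langle\alpha,\mu\rangle/q$ is $0$ if $\bar y^{-1}\alpha>0$,
and is $1$ otherwise. Summing over $\alpha\in R_+$ we find
$\varepsilon(\bar y)=e^{\pi ia(\Lambda)}e^{2\pi i\langle\rho,\mu\rangle/q}$.
Hence
\begin{equation}\label{char}
s(t_\mu\circ\lambda)=e^{\pi ia(t_\mu\circ\lambda)}\,\theta(\mu)\,X(\lambda),
\qquad
\theta(\mu)=e^{2\pi i(\rho/q-\lambda'-\rho-\kappa\mu'|\mu)} .
\end{equation}
The lattice $Q_k$ is $q$ times the coroot lattice, so the character $\theta$ is
trivial on it. Every coset of $W(0)$ contains an element $y$ as above.
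Therefore (\ref{char}) holds for all $\mu\in P^\vee$.

For $\Lambda_a=t_{\mu_a}\circ\lambda_a$ and ordinary $\nu$ we have
$a(\Lambda_1)+a(\Lambda_2)-a(t_{\mu_1+\mu_2}\circ\nu)=c$. So (\ref{char}) gives
$$s(\Lambda_1)s(\Lambda_2)=
(-1)^c\sum_\nu N_{\lambda_1\lambda_2}^\nu\,s(t_{\mu_1+\mu_2}\circ\nu).$$
Multiply by $S_{0\Lambda'}(S^{-1})_{\Lambda'\Lambda_3}$, sum over $\Lambda'$,
and compare with theorem \ref{main}.
\epf

For example, let $\g=sl_3$ and $k=-\frac32$. The nonzero weights in $P^k$ are
$-\frac32\omega_1$, $-\frac32\omega_2$ and $-\frac12\rho$. Their numbers
$(a_{\alpha_1},a_{\alpha_2},a_{\alpha_1+\alpha_2})$ are
$(\frac12,0,\frac12)$, $(0,\frac12,\frac12)$ and $(\frac12,\frac12,0)$. All
products among these three modules vanish in $\cO_k$. The square of each gives
the vacuum in degree $2$, with Verlinde number $1$. Two different ones give the
third in degree $1$, with Verlinde number $-1$.

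Finally, the formula for the Euler characteristic needs no positivity. It
holds for arbitrary Weyl twists and spectral flows of the modules.

\begin{theorem}
Let $\bw\in\tW^n$ be arbitrary, and keep the other notation of theorem
\ref{bwb}. Then $\bigoplus_jH_j(\bw;\bL)$ is finite-dimensional, and
$$\sum_j(-1)^j\dim H_j(\bw;\bL)=
e^{\pi id}\,N(t_\mu\circ\lambda_1,\lambda_2,\dots,\lambda_n).$$
\end{theorem}
\pf We first show that $\cC(\bL)$ is holonomic. If all weights are ordinary,
it is generated by the tensor product of the top levels, which is
finite-dimensional and stable under each $\g[[z_a]]$. So its characteristic
variety consists of covectors which come from the stack of $G$--bundles. These
are the covectors conormal to the loci where the $G$--bundle has a fixed
isomorphism type. On $\PP^1$ there are locally finitely many such loci, so
$\cC(\bL)$ is holonomic. Holonomicity is preserved by $\pi$, and by $s_i$
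because of (\ref{ex0}). Hence it holds for all $\bL$. In particular
$\bigoplus_jH_j$ is finite-dimensional.

Let $\alpha_i\notin R(\Lambda_a)$, and consider the holonomic modules $E_j$ of
proposition \ref{radon}(3) for $\varphi=\varphi_0\dot\bw$. Let $\alpha$ be the
finite part of $w_a\alpha_i$. The torus $T$ acts by automorphisms of the
trivial bundle. So for $\tau\in T$ we have
$$\varphi\,\gamma_i(\alpha(\tau)v)=\varphi\,\gamma_i(v)\,\iota(\tau),$$
where $\iota$ is a homomorphism from $T$ to the maximal torus of $\hat I$. By
(\ref{gauge}), the operator $v\partial$ is locally finite on $E_j$. Its
generalized eigenspaces $E_j^{(b)}$ are finite-dimensional, since $E_j$ is
finitely generated.

The maps $\partial:E_j^{(b)}\to E_j^{(b-1)}$ and $v:E_j^{(b-1)}\to E_j^{(b)}$
are bijective for $b\ne0$. Hence $\partial$ and $v$ have opposite indices on
$E_j$. By (\ref{ex1}) and (\ref{ex2}), the Euler characteristics for
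$(\bw;s_i\circ\bL)$ and $(\bw s_i;\bL)$ are opposite. By lemma \ref{comb},
applied to $w_a$ or to $w_as_i$, their values of $d$ differ by $\pm1$.

The moves in parts (1) and (2) of proposition \ref{radon} change neither the
Euler characteristic nor $d$. So we may reduce to $\bw=(1,\dots,1)$, where
theorem \ref{bwb} applies.
\epf

\end{document}
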